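# Uniformization of noncollapsed Kähler manifolds with almost nonnegative orthogonal bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete noncompact Kähler manifold of dimension $n\ge2$ with nonnegative orthogonal bisectional curvature, satisfying a Sobolev inequality. We prove that $M$ is biholomorphic to $\mathbb C^n$ unless its universal cover splits off a compact factor. We assume no sign for the Ricci curvature and no curvature bound. We also prove a stable version with no pointwise curvature hypothesis, in which the negative part of the curvature is small in a scale-invariant integral norm.

## 1. Introduction

Throughout, $(M,g_0)$ is a connected, complete, noncompact Kähler manifold of complex dimension $n\ge2$. We write $B^\perp\ge0$ if $R(X,\bar X,Y,\bar Y)\ge0$ for all *orthogonal* $(1,0)$-vectors $X,Y$.

### Previous results

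Chen and Zhu [CZ] assumed nonnegative bisectional curvature, Euclidean volume growth, and scalar curvature decay of order $r^{-1-\epsilon}$. They proved that $M$ is Stein, homeomorphic to $\mathbb R^{2n}$, and biholomorphic to a pseudoconvex domain in $\mathbb C^n$. The strongest later results that we know are the following.

1. Nonnegative bisectional curvature and Euclidean volume growth imply $M\cong\mathbb C^n$. This is due to Liu [Liu], after work of Chen–Tang–Zhu [CTZ] and Chau–Tam [CT] for bounded curvature. Lee–Tam [LT1] gave another proof.
2. If $B^\perp\ge0$, $\mathrm{Ric}\ge0$, and the volume growth is Euclidean, then $M$ is biholomorphic to a pseudoconvex domain homeomorphic to $\mathbb R^{2n}$ (Lee–Tam [LT2, Corollary 1.1]).
3. Without a volume hypothesis, Datar–Pingali–Seshadri [DPS] obtain $M\cong\mathbb C^2$ for surfaces of positive sectional curvature. A recent preprint of OpenAI [OAI] obtains $M\cong\mathbb C^n$ when the bisectional curvature is strictly positive everywhere.

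### New results

Our noncollapsing hypothesis is
$$\Big(\int_M|u|^{\frac{2n}{n-1}}\Big)^{\frac{n-1}{n}}\le S\int_M\big(|\nabla u|^2+\mathrm{scal}_+\,u^2\big)\qquad\text{for all }u\in C_c^\infty(M).\tag{S}$$
It holds if the Yamabe constant is positive. It also follows from the Euclidean Sobolev inequality, and hence from $\mathrm{Ric}\ge0$ and Euclidean volume growth.

**Theorem A.** *Suppose that $B^\perp\ge0$ and that (S) holds. Then either $M$ is biholomorphic to $\mathbb C^n$, or its universal cover is a Kähler product with a compact factor of positive dimension.*

**Corollary B.** *Suppose that $B^\perp\ge0$. Then $M$ is biholomorphic to $\mathbb C^n$ in each of the following cases:*

1. *$\mathrm{Ric}\ge0$ and the volume growth is Euclidean;*
2. *(S) holds and $B^\perp>0$ at one point.*

For the stable version, let $\lambda_1\le\dots\le\lambda_n$ be the Ricci eigenvalues. Put
$$\beta=\max\Big\{0,\ -\min_{X,Y\text{ orthonormal}}R(X,\bar X,Y,\bar Y)\Big\},\qquad \mu=\begin{cases}\beta,&n\ne3,\\ \max\{\beta,-\lambda_1/4\},&n=3.\end{cases}$$
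In every dimension, $\mu$ is at most the negative part of the bisectional curvature. For $f\ge0$ we use the Lorentz norm
$$\|f\|_{n,1}=\int_0^\infty \mathrm{Vol}\{f>s\}^{1/n}\,ds .$$
The number $\|\mu\|_{n,1}$ is invariant under scaling of the metric.

Call $F\subset M$ a *fibre* if it is a compact, connected, simply connected complex submanifold with $0<\dim F<n$ and topologically trivial normal bundle.

**Theorem C.** *There is $\varepsilon=\varepsilon(n,S)>0$ such that, if (S) holds and $\|\mu\|_{n,1}\le\varepsilon$, then $M$ is biholomorphic to $\mathbb C^n$ if and only if it contains no fibre.*

Corollary B(1) contains the theorems of Chen–Zhu and Liu, and shows that the domain in the Lee–Tam theorem is biholomorphic to $\mathbb C^n$. Theorem A also removes the hypothesis $\mathrm{Ric}\ge0$, which does not follow from the others (see §8). Theorem C allows curvature of both signs. These theorems neither imply nor follow from [OAI], which requires strictly positive bisectional curvature but no noncollapsing. We do not use [OAI].

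Three examples show the role of the hypotheses.

- The product $\mathbb P^1\times\mathbb C^{n-1}$ realizes the second alternative of Theorem A.
- Flat $\mathbb C^*\times\mathbb C^{n-1}$ shows that (S) cannot simply be omitted.
- The Eguchi–Hanson metric satisfies (S), has $\|\mu\|_{2,1}<\infty$, and has no fibre. So smallness is needed in Theorem C.

### Method

We build an immortal Kähler–Ricci flow by the inductive scheme of Hochard [Ho], Simon–Topping [ST] and Lee–Tam [LT1, LT2]. That scheme normally uses a lower Ricci bound. We replace this bound by four arguments.

- Noncollapsing follows from (S) through an elliptic estimate for the reduced distance.
- Curvature much larger than $1/t$ produces a fibre.
- The Chern–Levine–Nirenberg inequality gives the upper volume bound needed to propagate almost nonnegative curvature.
- The metrics $g(t)/t$ contract at a definite rate, even where $g(t)$ expands.

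As in Chau–Tam [CT], $M$ is then a non-autonomous basin of attraction. The theorem of Bera–Verma [BV] identifies this basin with $\mathbb C^n$.

## 2. Conventions and quoted results

A *flow* is a smooth Kähler solution of $\partial_tg=-2\mathrm{Ric}$ on a fixed complex manifold $U$. It may be incomplete. We write $\Box=\partial_t-\Delta$, with the Riemannian Laplacian. Thus $\Delta f=2\operatorname{tr}_\omega i\partial\bar\partial f$ and $\mathrm{scal}=2\sum\lambda_j$. The symbols $B_t,d_t,dV_t$ refer to $g(t)$, and $\mathbb B_r\subset\mathbb C^n$ is the Euclidean ball. Differential inequalities for $\beta,\mu,\lambda_1$ are meant in the barrier sense.

We use Shi's local derivative estimates, Hamilton's compactness theorem, the Cheeger–Gromov–Taylor (CGT) injectivity radius estimate, and Perelman's $\mathcal L$-geometry. We also use the following results.

**(Q1) Distance distortion** ([Pe, Lemma 8.3], [LT3, Lemma 2.1]). Suppose $|\mathrm{Rm}|\le b/t$. There is $\gamma=\gamma(n,b)$ such that, if $B_0(x,r+\gamma\sqrt t)\Subset U$, then
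$$d_s(x,y)\le d_t(x,y)+\gamma(\sqrt t-\sqrt s)\qquad\text{for }y\in B_t(x,r),\ 0\le s\le t.$$

**(Q2) Local maximum principle** ([LT3, Theorem 1.1], rescaled). Let $\phi,V$ be continuous on $U\times[0,T]$, with $|\mathrm{Rm}|,\phi,V\le\alpha/t$. Suppose $\Box\phi\le V\phi$ wherever $\phi>0$, and $\phi(\cdot,0)\le0$ on $B_0(x,r)\Subset U$. Then $\phi(x,t)\le4r^{-2}$ for $t\le\min\{T,c(n,\alpha)r^2\}$.

**(Q3) Chen's estimate** ([Ch], [ST, Lemma 4.2]). Suppose $|\mathrm{Rm}|\le b/t$, $B_t(x,r)\Subset U$ for all $t$, and $|\mathrm{Rm}|(\cdot,0)\le r^{-2}$ on $B_0(x,r)$. Then $|\mathrm{Rm}|(x,t)\le C(n,b)r^{-2}$.

**(Q4) Holomorphic charts** ([TY, Proposition 1.2]; see also [CT]). Let $B_h(x,1)$ be a relatively compact ball in a Kähler manifold. Assume bounds on the curvature and its derivatives, and a lower bound on $\mathrm{inj}(x)$. Then there is a holomorphic embedding $\Phi:\mathbb B_1\to B_h(x,1)$ with $\Phi(0)=x$ and $C^{-2}g_{\rm Euc}\le\Phi^*h\le C^2g_{\rm Euc}$. The constant $C$ depends only on $n$ and the bounds.

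**(Q5) Ancient flows.** A complete ancient flow with $B^\perp\ge0$ has nonnegative bisectional curvature [LN]. If it also has bounded curvature and is $\kappa$-noncollapsed at all scales, its universal cover is a Kähler product $X\times\mathbb C^k$, with $X$ a Hermitian symmetric space of compact type or a point [Li, Theorem 1.1].

**(Q6) Basins** [BV]. Let $G_j\in\mathrm{Aut}(\mathbb C^n)$ satisfy $c_1|z|\le|G_j(z)|\le c_2|z|$ on a fixed ball about $0$, where $0<c_1<c_2<1$. Then $\{z:G_j\circ\dots\circ G_0(z)\to0\}$ is biholomorphic to $\mathbb C^n$.

## 3. Curvature inequalities

Let $A$ be an algebraic Kähler curvature tensor with $B^\perp\ge0$, and let $(e_i)$ be a unitary frame. Apply the hypothesis to the pair $e_i\pm e^{\sqrt{-1}\vartheta}e_j$ and average over $\vartheta$. This gives $A_{i\bar ii\bar i}+A_{j\bar jj\bar j}\ge0$. Hence
$$\mathrm{Ric}^A_{i\bar i}+\mathrm{Ric}^A_{j\bar j}\ge0\qquad(i\ne j).\tag{3.1}$$
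Let $I_{i\bar jk\bar l}=\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}$ and $c_n=2n(n+1)$. The tensor $R+\beta I$ has $B^\perp\ge0$, so
$$\mathrm{scal}\ge-c_n\beta.\tag{3.2}$$

The next lemma is of the type found in [BCRW] and [LN].

**Lemma 3.1.** *Along a flow:*

1. *$\Box\beta\le C(n)|\mathrm{Rm}|\beta$ where $\beta>0$;*
2. *$\Box\mu\le\mathrm{scal}\,\mu+c_n\mu^2$ where $\mu>0$;*
3. *$\Box\lambda_1\ge2\lambda_1^2$ if $\beta\equiv0$.*

*Proof.* We use Uhlenbeck's evolving unitary frames. In a Ricci eigenframe,
$$\Box\lambda_1\ge2\sum_jR_{1\bar1j\bar j}\lambda_j\ge2\lambda_1^2-2\beta\sum_j(\lambda_j-\lambda_1).\tag{3.3}$$
This proves (3).

Now choose a frame with $R_{1\bar12\bar2}=-\beta<0$. We have $\Box R_{1\bar12\bar2}=2Q(R)$, where
$$Q(R)=\sum_{p,q}\big(R_{1\bar1p\bar q}R_{q\bar p2\bar2}-|R_{1\bar p2\bar q}|^2+|R_{1\bar2p\bar q}|^2\big).$$
The tensor $A=R+\beta I$ has $B^\perp\ge0$ and $A_{1\bar12\bar2}=0$. Hamilton's ODE preserves $B^\perp\ge0$ [GZ, Wi], so $Q(A)\ge0$. Put $a_i=\mathrm{Ric}^A_{i\bar i}$. Expanding gives
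$$Q(R)=Q(A)-\beta(a_1+a_2)+(n+1)\beta^2.$$
Thus $\Box\beta\le2\beta(a_1+a_2)$, which proves (1).

Suppose $\mu=\beta$ at the point. Then $\sum_{j\ge3}a_j\ge0$. This is trivial for $n=2$, and follows from (3.1) for $n\ge4$. For $n=3$ it follows from $\mathrm{Ric}^A=\mathrm{Ric}+4\mu g\ge0$. Therefore $2(a_1+a_2)\le\mathrm{scal}+c_n\mu$, and (2) follows.

In the remaining case, $n=3$ and $\mu=-\lambda_1/4>\beta$. Then $2\sum(\lambda_j-\lambda_1)=\mathrm{scal}+24\mu\ge0$, and (3.3) gives $4\Box\mu\le\mu(\mathrm{scal}+24\mu)$. This again implies (2). ∎

**Lemma 3.2 (Ricci gap).** *For each $a\ge1$ there is $\theta=\theta(n,a)\in(0,1)$ with the following property. Suppose a flow has $B=B_1(x,1/\theta)\Subset U$ and $\mathrm{inj}_{g(1)}(x)\ge1/a$. Suppose also that $|\mathrm{Rm}|\le a/t$ and $\beta\le\theta$ on $B\times[\theta,1]$. Then $1+2\lambda_1(x,1)\ge\theta$.*

*Proof.* Otherwise, compactness gives a complete connected flow on $(0,1]$ with $|\mathrm{Rm}|\le a/t$, $B^\perp\ge0$, and $1+2\lambda_1(x,1)\le0$ at some point.

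Apply the maximum principle to Lemma 3.1(3) on $[s,1]$, and let $s\to0$. We obtain $u:=1+2t\lambda_1\ge0$. Moreover,
$$\Box u\ge2\lambda_1u\ge-u/t.$$
Since $u(x,1)=0$, the strong maximum principle gives $u\equiv0$. Thus $\lambda_1=-1/(2t)$, and (3.1) gives $\lambda_j\ge1/(2t)$ for $j\ge2$.

The function $\sigma=\sum_{j\ge2}\lambda_j=\frac12\mathrm{scal}+\frac1{2t}$ is smooth. Since $\Box\,\mathrm{scal}=4\sum\lambda_j^2$, it satisfies
$$\Box\sigma=2\sum_{j\ge2}\lambda_j^2\ge\frac{2\sigma^2}{n-1},\qquad \sigma(\cdot,\tfrac14)\ge2(n-1).$$
Comparison with the ODE forces $\sigma$ to blow up by time $1/2$. This contradicts the curvature bound. ∎

## 4. Fibres

The first lemma is a version of Kodaira's stability theorem for smoothly converging complex structures.

**Lemma 4.1.** *Let $X$ be a compact simply connected Kähler manifold, and let $B\subset\mathbb C^k$ be a ball about $0$. Suppose integrable complex structures $J_i$ on $X\times B$ converge smoothly to the product structure $J$. Then, for large $i$, the graph of some map $X\to B$ is a $J_i$-complex submanifold with topologically trivial normal bundle.*

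*Proof.* Let $w$ be the coordinate on $B$ and $p$ the projection to $X$. For $J'$ near $J$, let $\pi'$ be the projection of $1$-forms onto their $J'$-$(1,0)$ parts. For a small map $s:X\to B$, let $\iota$ be its graph map.

The endomorphism $\xi\mapsto(\iota^*\pi'p^*\xi)^{1,0}$ of $\Lambda^{1,0}X$ is close to the identity. So there is a unique $\mathbb C^k$-valued $(1,0)$-form $\xi$ on $X$ such that
$$E(J',s):=\iota^*\alpha,\qquad \alpha:=\pi'(dw-p^*\xi),$$
has type $(0,1)$. Both $\xi$ and $E$ are smooth pointwise functions of $J'\circ\iota$ and $ds$. Also $E(J,s)=\bar\partial s$.

The operator $\bar\partial^*\bar\partial:C^{2,1/2}\to C^{0,1/2}$ is invertible on functions of mean zero. The implicit function theorem gives $s_i\to0$ in $C^{2,1/2}$ such that $E_i=E(J_i,s_i)$ satisfies $\bar\partial^*E_i=0$. The corresponding forms $\alpha_i$ tend to $dw$ in $C^1$.

Let $x^j$ be local holomorphic coordinates on $X$. The components of $\alpha_i$ and the forms $\pi_ip^*dx^j$ form a $J_i$-$(1,0)$ coframe. By integrability, $d\alpha_i$ lies in the ideal they generate. The coefficients can be taken to be $o(1)$, since $d\alpha_i\to0$.

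Pull this relation back by $\iota_i$, and restrict it to the common kernel of the forms $\iota_i^*\pi_ip^*dx^j$ in $TX\otimes\mathbb C$. This kernel converges uniformly to $T^{0,1}X$. Hence
$$|\bar\partial E_i|\le o(1)\,(|E_i|+|\nabla E_i|).$$
Since $H^{0,1}(X)=0$, we have $\|E_i\|_{H^1}\le C(\|\bar\partial E_i\|_2+\|\bar\partial^*E_i\|_2)$. Thus $E_i=0$ for large $i$. The tangent space of the graph is then $\ker\alpha_i$, which is $J_i$-invariant, and $\alpha_i$ trivializes the normal bundle. ∎

A flow is *$\kappa$-noncollapsed in* a set $P$ if $\mathrm{Vol}_tB_t(z,r)\ge\kappa r^{2n}$ whenever $B_t(z,r)\times[t-r^2,t]\subset P$ and $|\mathrm{Rm}|\le r^{-2}$ there.

**Lemma 4.2.** *There is $\Lambda=\Lambda(n,\kappa)\ge1$ with the following property. Let $h(t)$ be a flow on an open set $U\subset M$, with $B=B_{h(0)}(y,\Lambda)\Subset U$ and $|\mathrm{Rm}|(y,0)=1$. Suppose that in $B\times[-\Lambda,0]$ it is $\kappa$-noncollapsed, $|\mathrm{Rm}|\le4$, and $\beta\le1/\Lambda$. Then $M$ contains a fibre.*

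*Proof.* Take counterexamples $M_i$ with $\Lambda_i\to\infty$. A subsequence of the flows converges, together with the parallel complex structures. The limit is a complete, nonflat, noncollapsed ancient flow with bounded curvature and $B^\perp\ge0$. By (Q5) it is covered by $X\times\mathbb C^k$, with $\dim X>0$. Also $k>0$, since the $M_i$ are connected and noncompact.

Deck transformations respect the product. Every automorphism of $X$ has a fixed point, by the holomorphic Lefschetz formula. So the deck group acts freely and properly on $\mathbb C^k$, and $X\times B'$ embeds in the limit for a small ball $B'$. Lemma 4.1 now gives a fibre in $M_i$ for large $i$, a contradiction. ∎

**Lemma 4.3.** *If $B^\perp\ge0$ and $M$ contains a fibre $F$, then the universal cover of $M$ is a Kähler product $F\times N$.*

*Proof.* Let $d=\dim F$ and let $\nu$ be the normal bundle. For $X$ tangent and $Y$ normal,
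$$\langle\Theta^\nu(X,\bar X)Y,Y\rangle=R(X,\bar X,Y,\bar Y)+\sum_j|\langle \mathrm{II}(X,e_j),Y\rangle|^2 .$$
Both terms are nonnegative, while $\int_Fc_1(\nu)\wedge\omega^{d-1}=0$. Hence $F$ is totally geodesic and $\nu$ is flat. Since $F$ is simply connected and Kähler, $\nu$ has a parallel holomorphic frame and $H^1(F,\nu)=0$.

By Kodaira's theorem [Ko], $F$ moves in a smooth family with tangent space $H^0(F,\nu)$. Evaluation $H^0(F,\nu)\to\nu_x$ is an isomorphism at every $x$. So near $F$, the members of the family are the level sets of a holomorphic submersion $z=(z^1,\dots,z^{n-d})$.

The first paragraph applies to each level set. Thus each level set is totally geodesic, and its holomorphic conormal sections $dz^a$ are parallel along it. This means $\nabla dz^a(V,\cdot)=0$ for $V\in\ker dz$. By symmetry of the Hessian, $dz^a(\nabla_WV)=0$ for every section $V$ of $\ker dz$ and every $W$. So $\ker dz$ is parallel, and the metric near $F$ is locally a Kähler product. In particular, the nearby level sets are the images of the holomorphic isometries $x\mapsto\exp_x\xi(x)$, for small parallel normal fields $\xi$.

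Consider all holomorphic, isometric, totally geodesic immersions $F\to M$ homotopic to the inclusion. Let $\mathcal G$ be the set of their tangent planes. It is closed in the Grassmann bundle, by completeness and Arzelà–Ascoli.

Each such immersion has $c_1(\nu)=0$, so the preceding argument applies in its pulled-back tubular neighbourhood. Thus every plane in $\mathcal G$ extends locally to a parallel field of planes in $\mathcal G$. It follows that $\mathcal G$ is invariant under parallel transport, and that the curvature endomorphisms preserve each plane in $\mathcal G$.

By Ambrose–Singer, $T_xF$ is invariant under the restricted holonomy group. The de Rham theorem gives the splitting, and the factor tangent to $T_xF$ is a lift of $F$. ∎

## 5. A priori estimates

For $f\ge0$ on $(M,g_0)$, put
$$k_f(t)=\int_0^\infty\min\big\{1,\,t^{-n}\mathrm{Vol}\{f>s\}\big\}\,ds.$$
Direct computation gives
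$$t\,k_f(t)\le\|f\|_{n,1},\qquad\int_0^\infty k_f\,dt=\tfrac n{n-1}\|f\|_{n,1}.\tag{5.1}$$
If a linear operator $P$ satisfies $\|Pf\|_\infty\le C\min\{\|f\|_\infty,t^{-n}\|f\|_1\}$ for all $f\ge0$, then
$$\|Pf\|_\infty\le Ck_f(t).\tag{5.2}$$
To see this, write $f=\min(f,\sigma)+(f-\sigma)_+$ with $\sigma=\inf\{s\ge0:\mathrm{Vol}\{f>s\}\le t^n\}$.

**Standing assumptions for §§5–6.** The manifold $M$ satisfies (S), contains no fibre, and satisfies
$$\text{either}\quad\beta(g_0)\equiv0\quad\text{or}\quad\|\mu(g_0)\|_{n,1}\le\varepsilon.\tag{H}$$
Put $k=0$ in the first case and $k=k_{\mu(g_0)}$ in the second. In both cases $tk(t)\le\varepsilon$ and $\int_0^\infty k\le2\varepsilon$.

Let $U\subset M$ be open and $b\ge2$. A flow on $U\times[0,T]$ with $g(0)=g_0$ is *$b$-controlled* if, for $t>0$,
$$|\mathrm{Rm}|\le b/t,\qquad1+2t\lambda_1\ge1/b,\qquad\mathrm{Vol}_tB_t(x,\sqrt t)\ge t^n/b.$$
The last condition is required whenever $B_t(x,\sqrt t)\Subset U$. A point $(x,t)$ is *$L$-deep* if $B_0(x,L\sqrt t)\Subset U$.

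All these conditions are invariant under parabolic rescaling. Our aim is to show that sufficiently deep points satisfy bounds independent of $b$.

**Lemma 5.1.** *There are $L_0,C_0$, depending only on $n,b$, with the following property. Let $g$ be $b$-controlled. Let $D\Subset U$ be a smooth connected domain such that $(y,T)$ is $L_0$-deep for all $y\in\bar D$. Let $u$ solve*
$$\Box u=\mathrm{scal}\,u,\qquad u|_{\partial D}=0,\qquad u(\cdot,0)=f,$$
*where $0\le f\in C_c(D)$. Then $u(\cdot,t)\le C_0k_f(t)$ for $0<t\le T$.*

*Proof.* Constants in this proof depend only on $n,b$. Rescale so that $t=1$, and fix $y_0\in D$. By (5.2), it suffices to prove
$$u(y_0,1)\le C\min\{\|f\|_1,\|f\|_\infty\}.$$

For $L_0$ large, (Q1), Shi's estimates and CGT show that (Q4) applies to $g(1)$ at every $y\in\bar D$. Call the resulting chart $\Phi_y$. Fix a small $r=r(n,b)$ such that $4r$ is below the injectivity radius at these points and $B_1(y,4r)\subset\Phi_y(\mathbb B_{1/4})$.

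Extended by zero, $u$ is a nonnegative weak subsolution. The geometry is uniformly bounded for times in $[\frac12,1]$, so the mean value inequality gives
$$u(y_0,1)\le C\sup_{1/2\le s\le1}\int_{B_1(y_0,r)}u\,dV_s.\tag{5.3}$$
Since $\frac d{ds}\int_Du\,dV_s=\int_D\Delta u\,dV_s\le0$, we obtain the bound by $\|f\|_1$. The bound by $\|f\|_\infty$ takes three steps.

*Step 1: an upper volume bound.* In the chart $\Phi_y$, write $\omega(1)=i\partial\bar\partial\varphi$ on $\mathbb B_{1/2}$, with $|\varphi|\le C$. The bound $|\mathrm{Rm}|\le b/s$ gives $|\log\det g_{i\bar j}(s)|\le C(1+|\log s|)$. By the flow equation,
$$\omega(0)=i\partial\bar\partial\Big(\varphi-2\int_0^1\log\det g_{i\bar j}(s)\,ds\Big).$$
This potential is plurisubharmonic and bounded by $C$. The Chern–Levine–Nirenberg inequality yields
$$\mathrm{Vol}_0\,B_1(y,2r)\le C.\tag{5.4}$$

*Step 2: a weight.* Choose a maximal $r$-separated set $\{y_i\}\subset D$ for $d_1$, containing $y_0$. Join $y_i$ and $y_j$ when $d_1(y_i,y_j)<4r$. The resulting graph is connected and has degree at most $N=N(n,b)$. Let $m_i$ be the graph distance from $y_0$ to $y_i$.

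Choose cutoffs $0\le\chi_i\le1$, equal to $1$ on $B_1(y_i,r)$ and supported in $B_1(y_i,2r)$, with $|\nabla^2\chi_i|_{g(1)}\le C$. Put
$$\psi=\sum_i(2N)^{-m_i}\chi_i .$$
Then $\psi\ge1$ on $B_1(y_0,r)$. Adjacent vertices have comparable weights, so $i\partial\bar\partial\psi\le C\psi\,\omega(1)$ on $D$. At most $N^m$ vertices have $m_i=m$, so (5.4) gives $\int_D\psi\,dV_0\le C$.

*Step 3: the weighted mass.* The bound $1+2s\lambda_1\ge1/b$ implies $g(1)\le s^{1/b-1}g(s)$. The form $i\partial\bar\partial\psi$ does not depend on the metric. Hence $\Delta_{g(s)}\psi\le Cs^{1/b-1}\psi$ on $D$. The outward normal derivative of $u$ is nonpositive, so
$$\frac d{ds}\int_D\psi u\,dV_s=\int_D\psi\Delta u\,dV_s\le\int_Du\Delta\psi\,dV_s\le Cs^{1/b-1}\int_D\psi u\,dV_s .$$
The coefficient is integrable at $s=0$. Therefore $\int_D\psi u\,dV_s\le C\|f\|_\infty$ for $s\le1$, and (5.3) finishes the proof. ∎

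**Lemma 5.2.** *There are $L_1,C_1,\varepsilon_1>0$, depending only on $n,b$, with the following property. If $g$ is $b$-controlled, $\varepsilon\le\varepsilon_1$, and $(x,T)$ is $L$-deep with $L\ge L_1$, then*
$$\beta(x,t)\le C_1\Big(k(t)+\frac1{L^2T}\Big)\qquad(0<t\le T).$$

*Proof.* Rescale so that $T=1$. If $\beta(g_0)\equiv0$, apply (Q2) and Lemma 3.1(1).

In the other case, choose a smooth connected domain with $B_0(x,L/3)\subset D\subset B_0(x,L/2)$. Choose $f\in C_c(D)$ with $0\le f\le\mu(g_0)$ and $f=\mu(g_0)$ on $B_0(x,L/4)$. Let $u$ be as in Lemma 5.1, so that $u\le C_0k$. Put
$$w=\exp\Big(2c_nC_0\int_0^tk\Big)\,u .$$
For $\varepsilon_1$ small, the exponential is at most $2$. Then $w\le2C_0k$, and so $\Box w\ge\mathrm{scal}\,w+c_nw^2$. By Lemma 3.1(2), wherever $\mu>w$,
$$\Box(\mu-w)\le\big(\mathrm{scal}+c_n(\mu+w)\big)(\mu-w).$$
Both $\mu-w$ and the coefficient are at most $C(n,b)/t$. For $L$ large, (Q2) gives $(\mu-w)(x,t)\le64/L^2$. Since $\beta\le\mu$, the lemma follows. ∎

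**Lemma 5.3.** *There is $\kappa=\kappa(n,S)>0$, independent of $b$, with the following property. Let $g$ be $b$-controlled and let $(x,t)$ be $L$-deep, where $L$ and $1/\varepsilon$ are sufficiently large in terms of $n,S,b$. If $r^2<t$ and $|\mathrm{Rm}|\le r^{-2}$ on $B_t(x,r)\times[t-r^2,t]$, then $\mathrm{Vol}_tB_t(x,r)\ge\kappa r^{2n}$.*

*Proof.* Rescale so that $t=1$, and put $U'=B_0(x,L/2)$. By Lemma 5.2 and (3.2), we may assume $\mathrm{scal}(\cdot,s)\ge-k_*(s)$ on $U'$, where $k_*\ge0$ and $\int_0^1k_*\le1$.

For a curve $c:[0,\tau]\to U'$ starting at $x$, with $\tau\le1$, set
$$\mathcal L(c)=\int_0^\tau\sqrt\sigma\,\big(\mathrm{scal}+|c'|^2\big)_{g(1-\sigma)}\,d\sigma .$$
Let $l(y,\tau)$ be the infimum of $\mathcal L(c)/(2\sqrt\tau)$ over curves ending at $y$. Then $l\ge-\frac12$.

*Localization.* Suppose $\mathcal L(c)\le2\sqrt\tau(2n+1)$. Then $\int\sqrt\sigma|c'|^2\le4n+3$, and Cauchy–Schwarz gives $\int|c'|\le\sqrt{8n+6}$. By (Q1),
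$$d_{1-\sigma}(x,c(\sigma))\le\sqrt{8n+6}+\gamma,\qquad d_0(x,c(\sigma))\le\sqrt{8n+6}+2\gamma .$$
For $L$ large, all such curves therefore lie in a fixed compact subset of $U'$.

Consequently minimizers exist on $\{l<2n+1\}$, and the arguments of [Pe, §7] apply there as on a closed manifold. They show that $l$ is locally Lipschitz there and that $\min l(\cdot,\tau)\le n$. (The maximum principle argument for the latter uses only points of this sublevel set.) At $\tau=1$ they also give the distributional inequality
$$2\Delta l-|\nabla l|^2+\mathrm{scal}+l-2n\le0,\tag{5.5}$$
with respect to $g_0$.

*Volume of a sublevel set.* Put $\Omega=\{l(\cdot,1)<2n\}$, $v=e^{-l(\cdot,1)/2}$ and $w=v-e^{-n}$. Then
$$w\in H_0^1(\Omega),\qquad v\le e^{1/4},\qquad\sup w\ge e^{-n/2}-e^{-n}.$$
Inequality (5.5) says that $-4\Delta v+\mathrm{scal}\,v\le(2n-l)v$. Let $H=-4\Delta+\mathrm{scal}_+$ on $\Omega$, with Dirichlet conditions. By (3.2),
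$$Hw\le C(n)\big(1+\beta(g_0)\big)\quad\text{weakly in }\Omega .$$

The semigroup $e^{-sH}$ is sub-Markov. By (S) and Varopoulos' theorem [Da, Theorem 2.4.2], it satisfies $\|e^{-sH}\|_{L^1\to L^\infty}\le C(n,S)s^{-n}$. Apply (5.2) and (5.1) to the positive operator $H^{-1}=\int_0^\infty e^{-sH}ds$. We obtain
$$e^{-n/2}-e^{-n}\le\sup w\le C(n,S)\big(\mathrm{Vol}_0(\Omega)^{1/n}+\varepsilon\big).$$
For small $\varepsilon$, this gives $\mathrm{Vol}_0(\Omega)\ge c(n,S)$.

Thus the minimizing $\mathcal L$-geodesics from $(x,1)$ to $\Omega\times\{0\}$ have reduced length at most $2n$, and their endpoints fill a volume at least $c(n,S)$. Perelman's noncollapsing theorem, in the local form [MT, Theorem 8.1], gives the conclusion with $\kappa$ depending only on $n$ and these two bounds. ∎

**Proposition 5.4.** *There are $a\ge1$ and $\theta>0$, depending only on $n,S$, with the following property. For each $b$ there are $L(n,S,b)$ and $\varepsilon(n,S,b)>0$ such that, under (H), every $L$-deep point $(x,t)$ of a $b$-controlled flow satisfies*
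$$|\mathrm{Rm}|\le a/t,\qquad\mathrm{inj}\ge\sqrt t/a,\qquad1+2t\lambda_1\ge\theta .$$

*Proof.* Rescale so that $t=1$. Take $\kappa$ from Lemma 5.3 and $\Lambda$ from Lemma 4.2, and put $a_0=4\Lambda^2$. Suppose that $|\mathrm{Rm}|(x,1)>a_0$.

Start with $(x_0,t_0)=(x,1)$. Given $(x_j,t_j)$, put
$$q_j=|\mathrm{Rm}|(x_j,t_j),\qquad P_j=B_{t_j}(x_j,\Lambda q_j^{-1/2})\times[t_j-\Lambda/q_j,\,t_j].$$
If $|\mathrm{Rm}|>4q_j$ somewhere in $P_j$, let $(x_{j+1},t_{j+1})$ be such a point.

Since $\sum\Lambda/q_j\le1/3$, all times involved lie in $[\frac12,1]$. Hence $4^j\le q_j\le2b$, and the process stops after a number of steps bounded in terms of $b$. By (Q1), all the $P_j$ lie over a $g_0$-ball about $x$ of radius $C(n,b)$.

For $L$ large and $\varepsilon$ small, Lemmas 5.2 and 5.3 therefore apply throughout the last $P_j$. There $\beta\le1$, $|\mathrm{Rm}|\le4q_j$, and the flow is $\kappa$-noncollapsed. After rescaling by $q_j$, Lemma 4.2 produces a fibre, a contradiction. Thus $|\mathrm{Rm}|\le a_0/t$ at all sufficiently deep points.

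Increase $L$ so that this bound holds on $B_1(x,1)\times[\frac12,1]$. Lemma 5.3 with $r=(2a_0)^{-1/2}$, followed by CGT, gives $\mathrm{inj}_{g(1)}(x)\ge1/a$ for some $a=a(n,S)\ge a_0$.

Finally, take $\theta=\theta(n,a)$ from Lemma 3.2. Increase $L$ and decrease $\varepsilon$ once more. Then (Q1), the curvature bound just proved, and Lemma 5.2 give all the hypotheses of Lemma 3.2, which yields the third estimate. ∎

## 6. Construction of the flow

We need a uniform local existence lemma. A similar statement is proved in [LT1] using the Chern–Ricci flow. We give a direct proof. Write $V_r$ for the $r$-neighbourhood of $V$.

**Lemma 6.1.** *Let $(U,h)$ be Kähler, and let $V\subset U$ be open with $V_4\Subset U$. Suppose $\mathrm{inj}\ge c$ and $|\nabla^j\mathrm{Rm}|\le A_j$ on $V_4$ for all $j\ge0$. Then there is a flow on $V\times[0,\delta]$ starting at $h$, with $|\mathrm{Rm}|+|\partial_t\mathrm{Rm}|\le K$. The constants $\delta,K>0$ depend only on $n$, $c$ and the $A_j$.*

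*Proof.* Let $\omega$ and $\rho$ be the Kähler and Ricci forms of $h$. Put
$$\omega_\varphi=\omega-2t\rho+i\partial\bar\partial\varphi,\qquad\mathcal N(\varphi)=2\log(\omega_\varphi^n/\omega^n)-\Delta_h\varphi .$$
Choose a smooth open set $D$ with $V_3\subset D\Subset U$. Choose a $1$-Lipschitz cutoff $\chi$ equal to $1$ on $V_1$ and to $0$ outside $V_2$.

Consider functions $f$ in the parabolic Hölder space $C^{1/2,1/4}(D\times[0,\delta])$ which vanish at $t=0$ and outside $V_2$. Let $\varphi_f$ solve $(\partial_t-\Delta_h)\varphi_f=f$ with zero initial and boundary values. Then $|\varphi_f|\le\delta\|f\|$. Interior Schauder estimates bound the Hölder norm of $\nabla^2\varphi_f$ on $V_2\times[0,\delta]$ by $C\|f\|$. The constant is independent of $D$ and of $\delta\le1$, as one sees by extending both functions by zero to negative times.

The linear term of $2\log(\omega_\varphi^n/\omega^n)$ in $i\partial\bar\partial\varphi$ is $\Delta_h\varphi$. So on a small ball $\|f\|\le\eta$, the map $f\mapsto\chi\mathcal N(\varphi_f)$ has norm at most $C(\delta^{3/4}+\eta^2)$ and Lipschitz constant at most $C(\delta^{3/4}+\eta)$. Choosing $\eta$ and then $\delta$ small, we obtain a fixed point.

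On $V_1$ it satisfies $\partial_t\varphi=2\log(\omega_\varphi^n/\omega^n)$, so $\omega_\varphi$ is a flow there. Schauder bootstrapping, interior in space and up to $t=0$, gives smoothness and the stated bounds on $V$. ∎

**Theorem 6.2.** *There are $b$ and $\varepsilon>0$, depending only on $n,S$, such that under the standing assumptions there is a complete $b$-controlled flow on $M\times[0,\infty)$.*

*Proof.* Fix $p\in M$, and take $a,\theta$ from Proposition 5.4.

*Extension step.* For the moment let $b$ be arbitrary, with the corresponding $L,\varepsilon,\gamma$. Put $L'=L+\gamma+6$. Suppose $g$ is $b$-controlled on $B_0(p,R)\times[0,T]$, and let $V=B_0(p,R-L'\sqrt T)$. Rescale so that $T=1$.

By (Q1), the $5$-neighbourhood of $V$ for $g(1)$ is relatively compact and consists of $L$-deep points. On it, Proposition 5.4 gives $|\mathrm{Rm}|\le2a$ for $t\in[\frac12,1]$. At $t=1$ it also gives $\mathrm{inj}\ge1/a$ and $1+2\lambda_1\ge\theta$.

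Shi's estimates and Lemma 6.1 extend the flow smoothly to $V\times[0,1+\delta]$. The constants $\delta$ and $K$ depend only on $n,a$. Decrease $\delta$, in terms of $n,a,\theta$, so that on the new time interval
$$\tfrac12g(1)\le g(t)\le2g(1),\qquad1+2t\lambda_1\ge\theta/2.$$
If $t$ lies in this interval and $B_t(x,\sqrt t)\Subset V$, then this ball contains $B_1(x,\frac12)$. Its volume is therefore at least $c(n,a)$.

Thus the three control conditions hold on the new interval with a constant $b_*(n,a,\theta)$ **that does not depend on $b$**. We now fix
$$b\ge\max\{b_*,\,2,\,2/\mathrm{Vol}(\mathbb B_1)\}.$$
This determines $L$ and $\varepsilon$. We have shown that a $b$-controlled flow on $B_0(p,R)\times[0,T]$ yields one on
$$B_0(p,R-L'\sqrt T)\times[0,(1+\delta)T].$$

*Iteration.* Given an integer $j\ge1$, put
$$R=j+\frac{L'\sqrt j}{1-(1+\delta)^{-1/2}}.$$
Lemma 6.1 gives a flow starting at $g_0$ on $B_0(p,R+1)$. By smoothness, it is $b$-controlled on $B_0(p,R)\times[0,T_0]$ for some small $T_0>0$. Apply the extension step until the time first reaches $j$. The losses of radius form a geometric series with sum at most $R-j$, whatever the value of $T_0$. We obtain a $b$-controlled flow $g_j$ on $B_0(p,j)\times[0,j]$.

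*Limit.* By (Q1), (Q3) and $|\mathrm{Rm}|\le b/t$, the curvatures of the $g_j$ are uniformly bounded on compact subsets of $M\times[0,\infty)$ for large $j$. The flows have the same smooth initial metric, so Shi's estimates hold up to $t=0$. A subsequence converges locally smoothly to a flow on $M\times[0,\infty)$.

By (Q1), $B_t(x,r)\subset B_0(x,r+\gamma\sqrt t)$, both for the limit and for $g_j$ with $j$ large. Hence the limit is complete, and all three control conditions pass to it. ∎

## 7. From the flow to $\mathbb C^n$

**Theorem 7.1.** *If $M$ carries a complete $b$-controlled flow on $M\times[0,\infty)$, then $M$ is biholomorphic to $\mathbb C^n$.*

The charts below follow [CT]. The passage from germs to automorphisms is due to Fornæss–Stensønes [FS]; we include a proof.

*Proof. Step 1: contracting charts.* Fix $p\in M$. For $\tau>1$, put $h_j=\tau^{-j}g(\tau^j)$. These metrics have uniformly bounded geometry. By (Q4) there are charts $\Phi_j:\mathbb B_1\to M$ centred at $p$ such that
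$$C^{-1}|z|\le d_{h_j}(p,\Phi_j(z))\le C|z|,\qquad B_{h_j}(p,r/C)\subset\Phi_j(\mathbb B_r)\quad(r\le1).$$
The constant $C>1$ is independent of $j$ and $\tau$.

Since $\partial_t(g/t)=-(g+2t\,\mathrm{Ric})/t^2$, the control conditions give
$$\tau^{-C(n)b}h_j\le h_{j+1}\le\tau^{-1/b}h_j .$$
Choose $\tau$ with $\tau^{1/b}=4C^4$. Then $F_j=\Phi_{j+1}^{-1}\circ\Phi_j$ is defined on $\mathbb B_1$ and satisfies
$$\alpha|z|\le|F_j(z)|\le|z|/2$$
for a fixed $\alpha>0$. For each $0<r\le1$, the sets $\Phi_j(\mathbb B_r)$ increase and exhaust $M$.

*Step 2: automorphisms with the same jets.* Fix $N$ with $2^{-N}\le\alpha/2$. The $N$-jets of the $F_j$ at $0$ lie in a compact subset of the group of invertible $N$-jets fixing $0$.

Since $n\ge2$, each such jet is realized by an automorphism of $\mathbb C^n$ [Fo]. The jet map on automorphisms fixing $0$ is thus a continuous surjective homomorphism of Polish groups, so it is open. The images of the open sets $\{G:\max_{\overline{\mathbb B}_1}|G|<K\}$ form an increasing open cover of the jet group. One of them contains our compact set.

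Hence there are $G_j\in\mathrm{Aut}(\mathbb C^n)$, uniformly bounded on $\mathbb B_1$, and a constant $K'$ with
$$|G_j(z)-F_j(z)|\le K'|z|^{N+1}\qquad(z\in\mathbb B_1).$$
By Cauchy's estimates and the inverse function theorem, there is $r_1>0$ such that on $\mathbb B_{r_1}$ each $G_j^{-1}$ is $(2/\alpha)$-Lipschitz and
$$\tfrac\alpha2|z|\le|G_j(z)|\le\tfrac23|z|.$$

*Step 3: conjugation.* Put $E=4K'/\alpha$, and choose $r\le r_1$ with $Er^N\le1$. Consider sequences of holomorphic maps $H_j:\mathbb B_r\to\mathbb C^n$ with $|H_j(z)-z|\le E|z|^{N+1}$. They form a complete metric space for the distance $\sup_{j,z}|H_j(z)-\tilde H_j(z)|/|z|^{N+1}$.

The map $(H_j)\mapsto(G_j^{-1}\circ H_{j+1}\circ F_j)$ preserves this space, because
$$|G_j^{-1}H_{j+1}F_j(z)-z|\le\tfrac2\alpha\big(2^{-N-1}E+K'\big)|z|^{N+1}\le E|z|^{N+1}.$$
Its Lipschitz constant is at most $2^{-N}/\alpha\le\frac12$. Its fixed point satisfies $H_{j+1}\circ F_j=G_j\circ H_j$. After decreasing $r$, every $H_j$ is injective and $\mathbb B_{r/2}\subset H_j(\mathbb B_r)\subset\mathbb B_{r_1}$.

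The maps
$$(G_{j-1}\circ\dots\circ G_0)^{-1}\circ H_j\circ\Phi_j^{-1}:\Phi_j(\mathbb B_r)\to\mathbb C^n$$
agree on overlaps. They define an injective holomorphic map $M\to\mathbb C^n$. By the two inclusions for $H_j(\mathbb B_r)$, its image is exactly the basin of attraction of $(G_j)$. This basin is biholomorphic to $\mathbb C^n$ by (Q6). ∎

## 8. Proofs of the main results, and an example

**Proof of Theorem C.** Take $\varepsilon$ from Theorem 6.2. If $M$ contains no fibre, Theorems 6.2 and 7.1 give $M\cong\mathbb C^n$. Conversely, $\mathbb C^n$ has no compact complex submanifold of positive dimension. ∎

**Proof of Theorem A.** If $M$ contains a fibre, apply Lemma 4.3. Otherwise the standing assumptions hold with the first alternative of (H), and Theorems 6.2 and 7.1 apply. ∎

**Proof of Corollary B.** In both cases (S) holds, so it suffices to exclude a splitting $\widetilde M=F\times N$ with $F$ compact of positive dimension. In case (1), Bishop–Gromov on $N$ would give $\mathrm{Vol}\,B(p,r)=O(r^{2n-2})$, contrary to Euclidean growth. In case (2), a vector tangent to $F$ and a vector tangent to $N$ would give a vanishing orthogonal bisectional curvature at every point. ∎

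**Example.** The hypotheses of Corollary B(2) do not imply $\mathrm{Ric}\ge0$. We use a $U(n)$-invariant metric on $\mathbb C^n$, in the spirit of Ni–Zheng [NZ].

Write $\omega=i\partial\bar\partial P(s)$ with $s=\log|z|^2$. Put $\tau=P'(s)$ and $\varphi(\tau)=P''(s)$. The flat metric has $\varphi=\tau$. Take
$$\varphi(\tau)=\tfrac12\tau(1+e^{-\tau}).$$
This metric is smooth at the origin. Since $\tau/2\le\varphi\le\tau$, comparison in the coordinates $(\tau,z/|z|)$ shows that it is bi-Lipschitz to Euclidean space. Hence it is complete and satisfies (S).

In a unitary frame with $e_1$ radial, the standard curvature formulas give, for $j\ge2$,
$$A=R_{1\bar11\bar1}=-\varphi''=e^{-\tau}\big(1-\tfrac\tau2\big),\qquad B=R_{1\bar1j\bar j}=-(\varphi/\tau)'=\tfrac12e^{-\tau},$$
$$C=R_{j\bar jj\bar j}=\frac{2(\tau-\varphi)}{\tau^2}=\frac{1-e^{-\tau}}\tau .$$
For orthogonal $X=(x_1,x')$ and $Y=(y_1,y')$,
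$$R(X,\bar X,Y,\bar Y)=(A+C)|x_1y_1|^2+B|x_1y'+y_1x'|^2+\tfrac C2\big(|x'|^2|y'|^2-|\langle x',y'\rangle|^2\big).$$
Since $A+C\ge2e^{-\tau}$ and $B,C>0$, we have $B^\perp>0$. However, the radial Ricci curvature is
$$A+(n-1)B=\tfrac12e^{-\tau}(n+1-\tau),$$
which is negative outside a compact set. So this metric satisfies the hypotheses of Corollary B(2), and those of none of the earlier results listed in §1.
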